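\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand\R{\mathbb{R}}
\newcommand\J{\mathcal{J}}
\newcommand\F{\mathcal{F}}
\newcommand\Gam{\mathbf{\Gamma}}
\newcommand\Del{\mathbf{\Delta}}
\newcommand\Sig{\mathbf{\Sigma}}
\newcommand\Lam{\mathbf{\Lambda}}
\newcommand\bd{\boldsymbol{\delta}}
\newcommand\res{\mathord{\upharpoonright}}

\title{Unreachability for Every Projective Pointclass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Assuming $AD$, we determine which projective pointclasses contain a sequence of distinct sets of any given length. For each uncountable successor cardinal $\lambda<\aleph_{\varepsilon_0}$ there is a least pointclass containing such a sequence of length $\lambda$. It is the class of $U$-limits of $\Del^1_{2n+1}$ sets, where $U$ is any measure on $\bd^1_{2n+1}$ whose ultrapower sends $\bd^1_{2n+1}$ to $\lambda$. Consequently, sequences of distinct sets from a projective pointclass are never longer than strictly increasing ones. Both conjectures in Levinson's paper on unreachability follow, at every projective level.
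\end{abstract}

\section{Introduction}

Our base theory is $ZF+AD+DC$. A pointclass is a family of sets of reals which contains the clopen sets and is closed under continuous preimages. No other closure is assumed.

\begin{definition}
An ordinal $\lambda$ is $\Gam$-reachable if it injects into $\Gam$, and $\Gam$-unreachable if it does not.
\end{definition}

The problem of unreachability, as formulated in \cite{LNS}, asks for the least $\Gam$-unreachable cardinal of each pointclass $\Gam$. Harrington's theorem \cite{Ha} gives an exact threshold for $\omega_1$.

\begin{theorem}[Harrington]\label{harrington}
$\omega_1$ is $\Gam$-reachable if and only if $\Gam$ contains every Borel set.
\end{theorem}

Later results concern particular pointclasses. Kechris \cite{Ke2} showed that $\bd^1_{2n+2}$ is $\Del^1_{2n+1}$-unreachable, and Jackson \cite{J90} improved this to $\Del^1_{2n+2}$. Hjorth \cite{Hj}, for $n=0$, and Sargsyan \cite{Sa} improved it to $\Sig^1_{2n+2}$ using directed systems of mice. With the same method, Levinson, Neeman, and Sargsyan \cite{LNS} treated the inductive-like pointclasses of $L(\R)$, and Levinson \cite{Le} found bounds for the classes $\Gam_{2n+1,m}$, which are optimal when $n=0$.

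Levinson made two conjectures. The first is that no pointclass strictly below $\Del^1_3$ reaches $\aleph_{\omega+1}$. The second is that every cardinal of uncountable cofinality between $\bd^1_4$ and $\bd^1_6$ is the least unreachable cardinal of some pointclass.

We solve the problem for all pointclasses of projective sets, by finding the analogue of Theorem \ref{harrington} for every successor cardinal below $\aleph_{\varepsilon_0}=\sup_n\bd^1_n$.

\begin{definition}
Let $\kappa$ be a Suslin cardinal of cofinality $\omega$, let $\delta=\kappa^+$, and let $\Del$ be the class of sets which are $\kappa$-Suslin and co-$\kappa$-Suslin. For a measure $U$ on $\delta$, the pointclass $\Lam_U$ consists of the sets
\[
\lim\nolimits_U A_\alpha=\{x:\{\alpha:x\in A_\alpha\}\in U\},
\]
where $\langle A_\alpha:\alpha<\delta\rangle$ is a sequence of sets in $\Del$.
\end{definition}

The main case is $\delta=\bd^1_{2n+1}$ and $\Del=\Del^1_{2n+1}$. We allow principal measures, for which $\Lam_U=\Del$. We write $j_U$ for the ultrapower map.

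\begin{theorem}\label{main}
Let $\kappa$ be any Suslin cardinal of cofinality $\omega$ and $U$ any measure on $\delta=\kappa^+$. There is a cardinal $\lambda_U$ such that the following are equivalent for every pointclass $\Gam$.
\begin{enumerate}
\item $\lambda_U$ is $\Gam$-reachable.
\item There is a strictly increasing sequence of $\Gam$-sets of length $\lambda_U$.
\item There is a prewellordering of length $\lambda_U$ whose proper initial segments are all in $\Gam$.
\item $\Lam_U\subseteq\Gam$.
\end{enumerate}
If $\delta=\bd^1_{2n+1}$ for some $n$, or if $U$ is principal, then $\lambda_U=j_U(\delta)$.
\end{theorem}

In the projective hierarchy these thresholds account for all successor cardinals.

\begin{theorem}\label{rep}
Every successor cardinal $\lambda$ with $\bd^1_{2n+1}\le\lambda<\bd^1_{2n+3}$ equals $j_U(\bd^1_{2n+1})$ for some measure $U$ on $\bd^1_{2n+1}$.
\end{theorem}

The statement of Theorem \ref{rep} belongs to Jackson's theory of descriptions. The case $n=1$ is proved by Jackson and Khafizov \cite{JK}, and Zhu \cite{Zh} attributes the general statement to Jackson. Explicit assignments of measures to cardinals are studied in \cite{JL} and \cite{Bo}. We do not know of a complete published proof for all $n$. We give a short new one, which uses no descriptions beyond those behind Fact \ref{jackson} below.

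\begin{corollary}\label{solution}
Suppose $\Gam$ omits some projective set. The least $\Gam$-unreachable cardinal is
\[
\min\{j_U(\bd^1_{2n+1}): n<\omega,\ U\text{ is a measure on }\bd^1_{2n+1},\text{ and }\Lam_U\not\subseteq\Gam\}.
\]
\end{corollary}

\begin{corollary}\label{spectrum}
The least unreachable cardinals of the pointclasses which omit some projective set are exactly the uncountable successor cardinals below $\aleph_{\varepsilon_0}$.
\end{corollary}

Corollary \ref{spectrum} contains Levinson's second conjecture. His first conjecture is the case of Theorem \ref{main} in which $\delta=\bd^1_3$ and $U$ is principal.

The theorem of Hjorth and Sargsyan also follows. Suppose $j_U(\bd^1_{2n+1})=\bd^1_{2n+2}$. Then $U$ contains no bounded set, so increasing unions of length $\bd^1_{2n+1}$ are $U$-limits. Every $\Sig^1_{2n+2}$ set is such a union of $\Del^1_{2n+1}$ sets. Hence the selfdual class $\Lam_U$ properly contains $\Sig^1_{2n+2}$.

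We use no inner model theory. The proof of Theorem \ref{main} starts from Martin's game for partition relations, in the form where player II also plays a witness (compare Chan's almost everywhere uniformization \cite{Ch}). The new step is to build a given set from $\Lam_U$ into the way player I's moves are decoded. A winning strategy for II then yields a Wadge reduction of that set. For Theorem \ref{rep}, we show that a finitely iterated ultrapower has few ordinals closed under the images of all functions, and that the remaining ordinals are generated from these.

\section{Background and Notation}

General references are \cite{Ke1} and \cite{J10}. From now on $\kappa$ is a Suslin cardinal of cofinality $\omega$, possibly $\omega$ itself. We let $\delta=\kappa^+$, let $\Sig$ be the class of $\kappa$-Suslin sets, and let $\Del$ be as above. The Kunen--Martin theorem says that a wellfounded relation in $\Sig$ has rank less than $\delta$.

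\begin{fact}[{\cite[Sections 2 and 3]{J10}}]\label{basic}
$\delta$ is regular. $\Sig$ is nonselfdual and closed under continuous images and finite intersections. The complement of a $\Sig$-set is $\delta$-Suslin. $\Del$ is closed under Borel preimages and under wellordered unions and intersections of length less than $\delta$.
\end{fact}

\subsubsection*{Ultrapowers}

A measure is a countably complete ultrafilter on an ordinal. Ultrapowers are formed using all functions, and they are wellfounded by $DC$. We apply ultrapower maps only to ordinals and to relations and functions on ordinals. \L o\'s's theorem holds for the resulting structures, because they are wellordered. So any finite composition of ultrapower maps is elementary on such structures. It also commutes with countable unions and intersections.

\subsubsection*{Trees}

We write $|T|$ for the rank of the root of a wellfounded tree $T$. If $T$ is a tree on $\omega\times\kappa$ with $p[T]\notin\Del$, then the ranks of the wellfounded sections $T_x$ are unbounded in $\delta$. This is because $\{x:|T_x|<\gamma\}\in\Del$ for each $\gamma<\delta$, by Fact \ref{basic}.

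Suppose $T$ is any tree on $\omega\times\kappa$ with this unboundedness property, and $S$ is a tree on $\omega\times\delta$ with $p[S]=\R\setminus p[T]$. For a strategy $\tau$ for player II, let
\[
V_\tau=\{(r,s,t):(r,s)\in S\text{ and }(\tau(r),t)\in T\}.
\]
We write $S\res\beta$ and $V_\tau\res\beta$ for the subtrees whose entries are below $\beta$. The next lemma is the usual argument behind the Kunen and Martin trees.

\begin{lemma}\label{trees}
For each nondecreasing $G:\delta\to\delta$ there is $\tau$ such that $V_\tau$ is wellfounded and $|V_\tau\res\beta|>G(|T_x|)$ whenever $\beta\ge\kappa$ and $x\in p[S\res\beta]$.
\end{lemma}
\begin{proof}
Let I play $x$ and II play $y$. Player II wins if $T_x$ is illfounded, or if both sections are wellfounded and $|T_y|>G(|T_x|)$. A winning strategy for I would produce only wellfounded sections. By Kunen--Martin their ranks would be bounded below $\delta$, so II could defeat it. Hence II has a winning strategy $\tau$, and $V_\tau$ is wellfounded. A branch of $(S\res\beta)_x$ embeds $T_{\tau(x)}$ into $V_\tau\res\beta$.
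\end{proof}

\subsubsection*{Codings of Functions}

Given $G:\delta\to\delta$, call $F:\delta\to\delta$ \emph{$G$-fast} if $F$ is strictly increasing and
\[
F(p)>G\bigl(\sup\nolimits_{q<p}(F(q)+1)\bigr)\quad\text{for all }p<\delta.
\]

\begin{definition}
A coding assigns to each real $x$ a partial function $F_x$ from $\delta$ to $\delta$ so that:
\begin{enumerate}[(i)]
\item $\{x:F_x(p)=\gamma\}\in\Del$ for all $p,\gamma<\delta$.
\item If $K\in\Sig$ and $F_x(p)$ is defined for all $x\in K$, then $\sup_{x\in K}F_x(p)<\delta$.
\item For every $G:\delta\to\delta$, some $F_x$ is total and $G$-fast.
\end{enumerate}
The coding is full if every function from $\delta$ to $\delta$ is some $F_x$.
\end{definition}

Full codings are Martin's good codings. In the terminology of \cite{J10}, they witness that $\delta$ is $\delta$-reasonable.

\begin{lemma}\label{coding}
There is a coding.
\end{lemma}
\begin{proof}
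Fix $T$ and $S$ as above. For $\gamma<\delta$, let $\beta_\gamma<\delta$ be the least $\beta\ge\kappa$ such that some $x\in p[S\res\beta]$ has $|T_x|\ge\gamma$. Identify reals with strategies, and define by recursion
\[
F_\tau(p)=\max\{\gamma,|V_\tau\res\beta_\gamma|\},\quad\text{where }\gamma=\sup\nolimits_{q<p}(F_\tau(q)+1).
\]
The value is undefined if an earlier value is undefined or if the displayed tree is illfounded.

Condition (i) follows by induction on $p$ from Fact \ref{basic}, and (iii) follows from Lemma \ref{trees}. We prove (ii) by induction on $p$. By the induction hypothesis and regularity, the ordinals $\gamma$ which arise from $\tau\in K$ are bounded in $\delta$. For each such $\gamma$, the set of $\tau\in K$ giving rise to $\gamma$ is in $\Sig$. By Kunen--Martin, the ranks $|V_\tau\res\beta_\gamma|$ are bounded below $\delta$ on this set.
\end{proof}

\subsubsection*{The Projective Ordinals}

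Let $\kappa^1_{2n+1}$ be the cardinal predecessor of $\bd^1_{2n+1}$. It is a Suslin cardinal of cofinality $\omega$, and the corresponding class $\Sig$ is $\Sig^1_{2n+1}$.

\begin{fact}[Martin for $n=0$, Jackson; \cite{J88,J99,J10}]\label{jackson}
Let $\delta=\bd^1_{2n+1}$.
\begin{enumerate}[(a)]
\item There is a full coding, and $\delta\to(\delta)^\delta_2$.
\item If $\nu$ is a measure on an ordinal below $\delta$, then $j_\nu(\delta)=\delta$.
\item $\kappa^1_{2n+3}$ is the supremum of $j_U(\delta)$ over the $\delta$-complete measures $U$ on $\delta$.
\end{enumerate}
Moreover, $\sup_n\bd^1_n=\aleph_{\varepsilon_0}$.
\end{fact}

We use two standard consequences of the partition relation in (a); see \cite{J10}. By a theorem of Kleinberg, for each infinite regular $\rho<\delta$ the $\rho$-club filter is a normal measure on $\delta$. By a theorem of Martin, $j_U(\delta)$ is a cardinal for every measure $U$ on $\delta$.

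Martin and Woodin \cite{MW} proved that every tree on $\omega\times\kappa$ is weakly homogeneous when there is a Suslin cardinal above $\kappa$. The Martin--Solovay construction, together with (b), therefore gives the following.

\begin{fact}\label{ms}
Let $\delta=\bd^1_{2n+1}$ and let $T$ be a tree on $\omega\times\kappa$. There are measures $\nu_k$ on $\kappa$, for $k<\omega$, and a tree $S$ on $\omega\times\delta$ with $p[S]=\R\setminus p[T]$, such that whenever $T_x$ is wellfounded, $S_x$ has a branch whose $k$th entry is at most $j_{\nu_k}(|T_x|)$ for each $k$.
\end{fact}

\section{The Proofs}

\subsubsection*{Proof of Theorem \ref{main}}

Fix a measure $U$ on $\delta$ and a coding. If $\delta=\bd^1_{2n+1}$, take the coding to be full. For $w=(x,z,e)\in\R\times\R\times2$, let
\[
f_w(\alpha)=\sup_{m<\omega}\ \max\{F_x(\omega\cdot(2\cdot\alpha+e)+m),\ F_z(\omega\cdot\alpha+m)\},
\]
provided all these terms are defined. By Fact \ref{basic}, each set $\{w:f_w(\alpha)=\gamma\}$ is in $\Del$.

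Let $W$ be the set of $w$ such that $f_w$ is defined $U$-almost everywhere. Let $O=\{[f_w]_U:w\in W\}$, and let $\lambda_U$ be the order type of $O$. By (iii), $O$ is cofinal in $j_U(\delta)$. In particular $\lambda_U=\delta$ if $U$ is principal. If the coding is full, then $O=j_U(\delta)$.

The map $w\mapsto[f_w]_U$ induces a prewellordering $\le^*$ of $W$ of length $\lambda_U$. Its initial segment below $[g]_U$ is
\begin{equation}\label{segments}
\lim\nolimits_U\{(w,w'):f_w(\alpha)\le f_{w'}(\alpha)<g(\alpha)\}\in\Lam_U.
\end{equation}
So (4) implies (3). Taking fields of initial segments, (3) implies (2), and clearly (2) implies (1). The remaining implication rests on the following lemma.

\begin{lemma}\label{reduction}
Let $\langle B_\xi:\xi\in O\rangle$ be a sequence of nonempty sets of reals, and let $D\in\Lam_U$. There are $\xi_0<\xi_1$ in $O$ and a continuous $h:\R\to\R$ such that $h(u)\in B_{\xi_1}$ for $u\in D$ and $h(u)\in B_{\xi_0}$ for $u\notin D$.
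\end{lemma}
\begin{proof}
Write $D=\lim_U D_\alpha$ with $D_\alpha\in\Del$. Let $e(u,\alpha)$ be $1$ if $u\in D_\alpha$ and $0$ otherwise. Consider the game in which I plays $(u,x)$ and II plays $(z,y)$. Put
\[
E_{u,x}(\omega\cdot\alpha+m)=F_x\bigl(\omega\cdot(2\cdot\alpha+e(u,\alpha))+m\bigr).
\]
Conditions (i) and (ii) hold for the partial functions $E_{u,x}$. For (ii), split the given $\Sig$-set according to whether $u\in D_\alpha$, and project each piece onto the $x$-coordinate.

Suppose one of $E_{u,x}$ and $F_z$ is not total, and let $p$ be least such that one of them is undefined at $p$. Then I loses if $E_{u,x}(p)$ is undefined, and otherwise II loses. If both are total, the \emph{outcome} of the play is $\xi=[f]_U$, where
\[
f(\alpha)=\sup_{m<\omega}\max\{E_{u,x}(\omega\cdot\alpha+m),F_z(\omega\cdot\alpha+m)\}.
\]
Since $e(u,\alpha)$ is constant almost everywhere, $\xi\in O$. In this case II wins if and only if $y\in B_\xi$.

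\begin{claim}
Player I has no winning strategy.
\end{claim}
\begin{proof}
Suppose $\sigma$ is one. For $p\le\gamma<\delta$, consider the plays $(z,y)$ such that $F_z(q)$ is defined and less than $\gamma$ for all $q<p$. They form a $\Del$-set. Since $\sigma$ wins, its responses to these plays all have $E_{u,x}(p)$ defined. By (ii) and regularity, there is $G(\gamma)<\delta$ bounding these values for all $p\le\gamma$. We take $G(\gamma)$ to be the least bound.

Let $F_z$ be $G$-fast. Whatever $y$ is, the response of $\sigma$ to $(z,y)$ satisfies $E_{u,x}(p)<F_z(p)$ for all $p$. So the outcome $\xi$ does not depend on $y$. Player II defeats $\sigma$ by choosing $y\in B_\xi$.
\end{proof}

Let $\tau$ be a winning strategy for II. The same boundedness argument gives $G:\delta\to\delta$ with the following property. If $p\le\gamma$, and $E_{u,x}(q)$ is defined and less than $\gamma$ for all $q\le p$, then the response $(z,y)$ of $\tau$ to $(u,x)$ has $F_z(p)\le G(\gamma)$.

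Fix $x$ such that $F_x$ is $G$-fast. For any $u$, the function $E_{u,x}$ is total and strictly increasing. Also $E_{u,x}(p)$ and $E_{u,x}(p+1)$ are consecutive values of $F_x$. So the response of $\tau$ to $(u,x)$ satisfies
\[
F_z(p)\le G(E_{u,x}(p)+1)<E_{u,x}(p+1)\quad\text{for all }p.
\]
For $e<2$, let $g_e(\alpha)=\sup_m F_x(\omega\cdot(2\cdot\alpha+e)+m)$ and $\xi_e=[g_e]_U$. Then $\xi_0<\xi_1$. The displayed inequality gives $f(\alpha)=g_{e(u,\alpha)}(\alpha)$. So the outcome is $\xi_1$ if $u\in D$, and $\xi_0$ if $u\notin D$. We may assume $D\ne\emptyset,\R$, since otherwise a constant $h$ works. Then $\xi_0,\xi_1\in O$. Let $h(u)$ be the real $y$ which $\tau$ plays against $(u,x)$.
\end{proof}

\begin{lemma}\label{nomax}
For each $A\in\Lam_U$ there is $D\in\Lam_U$ which is a continuous preimage of neither $A$ nor $\R\setminus A$.
\end{lemma}
\begin{proof}
$\Lam_U$ inherits from $\Del$ closure under complements, finite unions, and Borel preimages. Let $A'\in\Lam_U$ be the join of $A$ and its complement. Fix a Borel map $\phi:\R^2\to\R$ such that every continuous function is $\phi(y,\cdot)$ for some $y$. Then $D=\{y:\phi(y,y)\notin A'\}$ is not a continuous preimage of $A'$.
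\end{proof}

Now assume (1), and let $\langle X_\xi:\xi\in O\rangle$ be distinct sets in $\Gam$. Suppose $A\in\Lam_U\setminus\Gam$. Let $\ell_y$ be the Lipschitz function coded by $y$, so that $(y,v)\mapsto\ell_y(v)$ is continuous. Since $A$ is not a continuous preimage of $X_\xi$, Wadge's lemma shows that
\[
B_\xi=\{y:X_\xi=\ell_y^{-1}[\R\setminus A]\}
\]
is nonempty. Take $D$ from Lemma \ref{nomax}, and then $\xi_0$, $\xi_1$, and $h$ from Lemma \ref{reduction}. Fix a real $v$ in exactly one of $X_{\xi_0}$ and $X_{\xi_1}$. The continuous map $u\mapsto\ell_{h(u)}(v)$ reduces $D$ either to $A$ or to $\R\setminus A$. This contradiction proves (4).

Finally, suppose $\omega\le\zeta<\lambda_U$, and let $\Gam_\zeta$ be the class of continuous preimages of the initial segment of $\le^*$ of length $\zeta$. By (\ref{segments}) and Lemma \ref{nomax}, $\Gam_\zeta\subsetneq\Lam_U$. Therefore
\begin{equation}\label{sharp}
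\zeta\text{ is }\Gam_\zeta\text{-reachable and }\lambda_U\text{ is }\Gam_\zeta\text{-unreachable.}
\end{equation}
It follows that $\lambda_U$ is a cardinal. This proves Theorem \ref{main}.

\subsubsection*{Proof of Theorem \ref{rep}}

Let $\delta=\bd^1_{2n+1}$. A principal measure handles $\lambda=\delta$, so suppose $\lambda=\mu^+$, where $\mu\ge\delta$ is a cardinal and $\lambda<\bd^1_{2n+3}$. By $DC$, $\lambda$ has uncountable cofinality. Hence $\lambda<\kappa^1_{2n+3}$. Fix a $\delta$-complete measure $U$ on $\delta$ with $\lambda<j_U(\delta)$. Note that $j_U$ is the identity below $\delta$.

We first put the Martin tree theorem in the form we need.

\begin{lemma}\label{martin}
There are $\theta<\delta$ and measures $\nu_k$ on $\kappa$, for $k<\omega$, with the following property. Let $\beta(\alpha)=\sup_k j_{\nu_k}(\alpha+\omega)$. For each $G:\delta\to\delta$ there is $H:\delta\times\delta^{<\omega}\to\delta$ such that, whenever $\theta\le\alpha<\delta$,
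\[
G(\alpha)+1\subseteq\{H(\alpha,s):s\in\beta(\alpha)^{<\omega}\}.
\]
\end{lemma}
\begin{proof}
Let $T'$ be a tree on $\omega\times\kappa$ with $p[T']\notin\Del$. For $t\in\kappa^{<\omega}$, let $R_t$ be the set of ranks which $t$ takes in wellfounded sections of $T'$. These $\kappa$ sets cover $\delta$. So for each infinite regular $\rho<\delta$, one of them is in the $\rho$-club measure. There are only countably many such $\rho$. Hence there are $t_0,t_1,\dots$ and a club $C\subseteq\delta\setminus\kappa$ with $C\subseteq\bigcup_l R_{t_l}$.

Define $T$ by letting $T_{\langle l\rangle^\frown x}$ consist of a new root followed by the nodes of $T'_x$ compatible with $t_l$. For each $\gamma\in C$ there is then $x$ with $\gamma\le|T_x|<\gamma+\omega$. Take $S$ and the $\nu_k$ from Fact \ref{ms} for $T$, and let $\theta=\min C$.

Given $G$, let $G'(\gamma)$ be the supremum of $G$ on the ordinals below the least element of $C$ above $\gamma$. Take $\tau$ from Lemma \ref{trees} for $G'$. If $\alpha\ge\theta$, let $\gamma=\max(C\cap(\alpha+1))$ and take $x$ with $\gamma\le|T_x|<\gamma+\omega$. Then $x\in p[S\res\beta(\alpha)]$, so
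\[
|V_\tau\res\beta(\alpha)|>G'(\gamma)\ge G(\alpha).
\]
Regard the nodes of $V_\tau$ as finite sequences of ordinals. Let $H(\alpha,s)$ be the rank of $s$ in $V_\tau\res\beta(\alpha)$, or $0$ if $s$ is not a node of this tree.
\end{proof}

Fix $\theta$, the $\nu_k$, and $\beta$. Let $e_k=j_{\nu_k}\res\delta$. By Fact \ref{jackson}(b), this is a strictly increasing function from $\delta$ to $\delta$. Call a map \emph{small} if it is a finite composition $j_{\nu_{k_1}}\circ\dots\circ j_{\nu_{k_m}}$, including the identity. Small maps fix $\delta$. Let
\[
\J=\{j_U\circ i:i\text{ is small}\}.
\]
This family is indexed by $\omega^{<\omega}$. Each $j\in\J$ maps $\delta$ into $\delta$ and has $j(\delta)=j_U(\delta)$.

The next lemma is a form of the wellfoundedness of linear iterations.

\begin{lemma}\label{stable}
For each finite $s\subseteq j_U(\delta)$ there is $j\in\J$ such that $j(e_k)(\zeta)=\zeta$ for all $k<\omega$ and $\zeta\in s$.
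\end{lemma}
\begin{proof}
Given $k_1,k_2,\dots$, write $i_m=j_{\nu_{k_1}}\circ\dots\circ j_{\nu_{k_m}}$. Call a sequence $\langle\gamma_m:m<\omega\rangle$ from $\delta$ a \emph{descent} for $k_1,k_2,\dots$ if
\[
\gamma_{m+1}\le i_m(e_{k_{m+1}})(\gamma_m)
\]
for all $m$, with strict inequality for infinitely many $m$.

There are no descents. Given one, choose functions $g_m$ with $\gamma_m=[g_m]_{\nu_{k_1}}$ for $m\ge1$. For almost every $t$, the sequence $\langle g_m(t):m\ge1\rangle$ is a descent for $k_2,k_3,\dots$, and each strict inequality remains strict. Moreover $g_1(t)\le\gamma_0$, strictly if the inequality for $m=0$ was strict. Repeating this using $DC$, the first terms form a nonincreasing sequence of ordinals which drops infinitely often.

If the lemma fails, choose $k_1,k_2,\dots$ recursively so that each $j_U(i_m(e_{k_{m+1}}))$ moves an element of $s$. Some $\zeta=[g]_U$ in $s$ is moved infinitely often. For almost every $\alpha$, the constant sequence with value $g(\alpha)$ is then a descent.
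\end{proof}

\begin{definition}
A closure point of $j\in\J$ is an ordinal $\xi<j(\delta)$ such that $j(G)(\gamma)<\xi$ for all $\gamma<\xi$ and all $G:\delta\to\delta$.
\end{definition}

\begin{lemma}\label{few}
Each $j\in\J$ has fewer than $\delta$ closure points.
\end{lemma}
\begin{proof}
Write $j=j_U\circ i$. For increasing pairs from $\delta$, put $(a,a')\sim(b,b')$ if there is a strictly increasing partial function $g$ from $\delta$ to $\delta$ with $i(g)(a)=b$ and $i(g)(a')=b'$. This is an equivalence relation.

\begin{claim}\label{classes}
There are fewer than $\delta$ equivalence classes.
\end{claim}
\begin{proof}
Given $a<a'<\delta$, take $\eta<\delta$ above $a'$. By the Milner--Rado theorem \cite{MR}, $\eta$ is the union of an increasing sequence of sets $Y_m$, $m<\omega$, each of order type less than the ordinal power $\kappa^\omega$. (Apply the theorem in $L[\pi]$ for a surjection $\pi:\kappa\to\eta$.) Since $i(\eta)=\bigcup_m i(Y_m)$, some $i(Y_m)$ contains both $a$ and $a'$. The transitive collapse of $Y_m$ shows that $(a,a')$ is equivalent to a pair below $i(\kappa^\omega)<\delta$.
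\end{proof}

For an equivalence class $d$, a \emph{$d$-sequence} is an increasing sequence $\langle a_\xi:\xi<\omega^2\rangle$ from $\delta$ such that $(a_\xi,a_\zeta)\in d$ whenever $\xi<\zeta$.

\begin{claim}\label{glue}
If $\vec a$ and $\vec b$ are $d$-sequences, there is a strictly increasing partial function $g$ with $i(g)(a_\xi)=b_\xi$ for all $\xi<\omega^2$.
\end{claim}
\begin{proof}
Choose strictly increasing partial functions $u_\xi$ and $v_\xi$ with $i(u_\xi)(a_0)=a_\xi$ and $i(v_\xi)(a_0)=b_\xi$. Let $\nu$ be the measure $\{Z\subseteq\delta:a_0\in i(Z)\}$.

For $\xi<\zeta$, let $w$ witness $(a_0,a_1)\sim(a_\xi,a_\zeta)$. Then $w(t)=u_\xi(t)$ and $w(u_1(t))=u_\zeta(t)$ on a set in $\nu$. For $t,t'$ in this set, $u_\xi(t)$ compares with $u_\zeta(t')$ exactly as $t$ compares with $u_1(t')$. Using $(a_0,a_1)\sim(b_\xi,b_\zeta)$, the same is true of $v_\xi(t)$ and $v_\zeta(t')$ on a set in $\nu$.

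Let $Z\in\nu$ be the intersection of these countably many sets. Then $g(u_\xi(t))=v_\xi(t)$, for $t\in Z$ and $\xi<\omega^2$, defines a strictly increasing partial function. Since $a_0\in i(Z)$, it is as required.
\end{proof}

Suppose $j$ has $\delta$ closure points. By Claim \ref{classes} and $\delta$-completeness, for any two of them $[h]_U<[h']_U$ the class of $(h(\alpha),h'(\alpha))$ is constant almost everywhere. This colors pairs with fewer than $\delta$ colors. Since $\delta$ carries a normal measure, there are closure points $[h_\xi]_U$, increasing in $\xi<\omega^2$, which are homogeneous for some color $d$. Thus $\vec h(\alpha)=\langle h_\xi(\alpha):\xi<\omega^2\rangle$ is a $d$-sequence for almost every $\alpha$.

For a sequence $\vec b$ of length $\omega^2$, let $\vec b^{\,*}=\langle\sup_m b_{\omega\cdot l+m}:l<\omega\rangle$. The set
\[
\F=\{\vec h(\alpha)^*:\alpha<\delta\}
\]
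is wellorderable. We will inject $\R$ into it.

Fix a $d$-sequence $\vec a$ and an ordinal $\eta<\delta$ above all its terms. Partition the increasing functions $f:\eta\to\delta$ according to whether
\begin{equation}\label{color}
\langle i(f)(a_\xi):\xi<\omega^2\rangle^*\in\F.
\end{equation}
Let $c:\delta\to\delta$ be the increasing enumeration of a homogeneous set, and let $G(\gamma)=c(\eta\cdot(\gamma+1))$. Call a $d$-sequence $\vec b$ \emph{sparse} if $i(G)(b_\xi)<b_{\xi+1}$ for all $\xi$.

Suppose $\vec b$ is sparse. Take $g$ from Claim \ref{glue}, restricted to $\eta$. For $t<\eta$ let
\[
f(t)=c\bigl(\eta\cdot\sup\{g(t'):t'\le t,\ t'\in\operatorname{dom}g\}+t\bigr).
\]
Then $f$ is an increasing function into the homogeneous set, and $g(t)\le f(t)<G(g(t))$ on $\operatorname{dom}g$. Hence $b_\xi\le i(f)(a_\xi)<b_{\xi+1}$ for all $\xi$. So for this $f$, the sequence in (\ref{color}) is $\vec b^{\,*}$. By homogeneity, $\vec b^{\,*}\in\F$ holds either for all sparse $\vec b$ or for none.

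Since the $[h_\xi]_U$ are closure points of $j_U\circ i$, the sequence $\vec h(\alpha)$ is sparse for almost every $\alpha$. Fix such an $\alpha$. As $\vec h(\alpha)^*\in\F$, we have $\vec b^{\,*}\in\F$ for all sparse $\vec b$. Any infinite selection of the $\omega$-blocks of $\vec h(\alpha)$ is again a sparse $d$-sequence. Therefore every infinite subsequence of the strictly increasing sequence $\vec h(\alpha)^*$ is in $\F$. This wellorders the reals, contradicting $AD$.
\end{proof}

We can now finish. Suppose that $\lambda\ne j_\nu(\delta)$ for every measure $\nu$ on $\delta$. For $j\in\J$ and $a\in j(\delta)^r$, where $0<r<\omega$, let
\[
X_j(a)=\{j(F)(a)\mid F:\delta^r\to\delta\}.
\]
The order type of $X_j(a)$ is the ultrapower of $\delta$ by $\{Z\subseteq\delta^r:a\in j(Z)\}$, which is isomorphic to a measure on $\delta$. So this order type is a cardinal different from $\lambda$. In particular,
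\begin{equation}\label{hull}
X_j(a)\subseteq\lambda\implies X_j(a)\text{ has order type at most }\mu.
\end{equation}

Let $M$ be the least set of ordinals which includes $\mu$, contains all closure points of all $j\in\J$, and is closed under successor and under the partial functions
\[
(a,\iota)\mapsto\text{the $\iota$th element of }X_j(a)\qquad(j\in\J).
\]
These are countably many finitary functions. So $|M|=\mu$ by Lemma \ref{few}. Let $\xi$ be the least ordinal not in $M$. Then $\xi$ is a limit ordinal and $\mu\le\xi<\lambda$.

By Lemma \ref{stable}, fix $j\in\J$ such that every $j(e_k)$ fixes both $\xi$ and $\lambda$. We have
\[
j(\beta)(\gamma)=\sup\nolimits_k j(e_k)(\gamma+\omega).
\]
Thus $j(\beta)(\gamma)\le\xi$ for $\gamma<\xi$. Since $\lambda$ has uncountable cofinality, also $j(\beta)(\gamma)<\lambda$ for $\gamma<\lambda$.

We check that $\lambda$ is a closure point of $j$. It suffices to consider nondecreasing $G$ and $j(\theta)\le\gamma<\lambda$, because $j(\theta)<\delta$. Applying $j$ to Lemma \ref{martin}, the set $j(\beta)(\gamma)^{<\omega}$ maps onto a superset of $j(G)(\gamma)+1$. So $j(G)(\gamma)$ has cardinality at most $\mu$, as required.

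On the other hand, $\xi$ is not a closure point of $j$, since $\xi\notin M$. So there are a nondecreasing $G$ and an ordinal $\gamma$ with $j(\theta)\le\gamma<\xi\le j(G)(\gamma)$. Take $H$ from Lemma \ref{martin}. Then $\xi=j(H)(\gamma,s)$ for a finite sequence $s$ of ordinals below $j(\beta)(\gamma)\le\xi$.

Let $a=\langle\gamma\rangle^\frown s$. Its entries are in $M$, and $\xi\in X_j(a)$. Each $F:\delta^r\to\delta$ is bounded by a function of its largest argument. Since $\lambda$ is a closure point, this gives $X_j(a)\subseteq\lambda$. By (\ref{hull}), $\xi$ is the $\iota$th element of $X_j(a)$ for some $\iota<\mu$. Hence $\xi\in M$, a contradiction. This proves Theorem \ref{rep}.

\subsubsection*{Proofs of the Corollaries}

Suppose $\Gam$ omits some $\Del^1_{2n+1}$ set. By Theorem \ref{main} for a principal measure, $\bd^1_{2n+1}$ is $\Gam$-unreachable. So the least unreachable ordinal $\lambda$ is an uncountable cardinal below $\aleph_{\varepsilon_0}$. By $DC$, a countable union of wellorderable subsets of $\Gam$ is wellorderable, so $\lambda$ does not have cofinality $\omega$. Every limit cardinal below $\aleph_{\varepsilon_0}$ has cofinality $\omega$, so $\lambda$ is a successor cardinal. Corollary \ref{solution} now follows from Theorems \ref{main} and \ref{rep}.

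Conversely, let $\mu<\aleph_{\varepsilon_0}$ be an infinite cardinal. By the same theorems, $\mu^+=\lambda_U$ for a measure $U$ on some $\bd^1_{2n+1}$. By (\ref{sharp}), $\mu^+$ is the least $\Gam_\mu$-unreachable cardinal. The class $\Gam_\mu$ omits some projective set, since otherwise it would reach every $\bd^1_{2m+1}$. This proves Corollary \ref{spectrum}.

\section{Open Problems}

Theorem \ref{main} gives exact thresholds above every Suslin cardinal of cofinality $\omega$. We have shown that they exhaust the successor cardinals only below $\aleph_{\varepsilon_0}$, because the proof of Theorem \ref{rep} depends on Fact \ref{jackson}. We expect the following to hold without this restriction.

\begin{conjecture}
Assume $AD^+$. For every pointclass $\Gam$ and every successor cardinal $\lambda<\Theta$, if $\lambda$ is $\Gam$-reachable, then there is a prewellordering of length $\lambda$ whose proper initial segments are all in $\Gam$.
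\end{conjecture}

We also do not know whether $\lambda_U=j_U(\delta)$ always holds in Theorem \ref{main}. Our proof gives this equality whenever $\delta$ has a full coding.

\end{document}
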